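\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Aut}[1]{|\mathrm{Aut}({#1})|}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\red}{\mathrm{red}}
\title[Secondary Terms for $D_6$ Fields]{Secondary Terms for $D_6$ Fields: Cubic Discriminants Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
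We prove that the discriminants of cubic fields have level of distribution greater than $1/2$. We use this to count $D_6$ fields by Artin conductor with a secondary term and a power saving. We also obtain power-saving asymptotics for every other inertial ordering of $D_6$ fields, and for the $6$-torsion in narrow class groups of quadratic fields. The main tool is the effective equidistribution of periodic $\SL_2$-orbits in $\mathrm{Sp}_4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a sextic field whose normal closure has Galois group $D_6$, the dihedral group of order $12$. Its \textit{conductor} $C(L)$ is the Artin conductor of the faithful $2$-dimensional representation of this group. The groups $D_4$ and $D_6$ are the Weyl groups of types $B_2$ and $G_2$, and each has an outer automorphism exchanging its two classes of reflections. Altu\u g, Shankar, Varma, and Wilson \cite{ASVW} used this automorphism to count $D_4$ fields by conductor, and Friedrichsen \cite{Fr} found the secondary term. The group $D_6$ is the one case for which Lee \cite{Lee}, counting two-dimensional tori by conductor, obtained bounds but no asymptotic formula.

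We settle this case, including the secondary term. Put $A(s)=\prod_p(1-p^{-s})^2A_p(s)$, where, with $x=p^{-s}$,
\begin{align*}
A_2&=1+3x^2+4x^3+2x^4+4x^5+6x^6,\\
A_3&=1+2x+x^2+4x^3+4x^4+6x^5,\qquad A_p=1+2x+3x^2\quad(p\ge5).
\end{align*}
In particular $A(1)=\frac{83}{88}\prod_p(1-4p^{-3}+3p^{-4})$.

\begin{theorem}\label{conductor}
For some $\delta>0$, the number of isomorphism classes of sextic $D_6$ fields with $C(L)\le X$ is
$$\frac{A(1)}{3}X\log X+\left(\frac{(2\gamma_0-1)A(1)+A'(1)}{3}-\frac{2}{3\zeta(3)}\right)X+O(X^{1-\delta}),$$
where $\gamma_0$ is Euler's constant.
\end{theorem}

The method applies to all orderings by inertia. Write $D_6=S_3\times C_2$, with $L$ fixed by a transposition in $S_3$. Let $\wt$ be a class function on $D_6$ that is $0$ at the identity and a positive integer elsewhere. A \textit{height} is a product $H(L)=\prod_pH_p(L)$. For $p\ge5$ we require $H_p(L)=p^{\wt(g)}$, where $g$ generates the inertia group at $p$. For $p=2,3$, the factor $H_p$ may be any positive integer depending only on the conjugacy class of the map from inertia to $D_6$. Let $a$ be the least positive weight. Among the conjugacy classes of weight $a$, suppose that $\alpha$ consist of reflections, $\beta$ consist of elements of order $3$ or $6$, and $\gamma$ are central.

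\begin{theorem}\label{heights}
For every height $H$ there are $\delta>0$ and a polynomial $P_H$ of degree exactly $\beta+\gamma+\max(\alpha,\beta)-1$ such that
$$\#\{L: H(L)\le X\}=X^{1/a}P_H(\log X)+O(X^{1/a-\delta}).$$
\end{theorem}

For the product of the ramified primes, the degree is $4$. For the discriminant of the normal closure, we find that the number of Galois $D_6$ fields of discriminant at most $X$ is $X^{1/6}P(\log X)+O(X^{1/6-\delta})$ with $P$ quadratic. Koymans, Lemke Oliver, Sofos, and Thorne \cite{KLST} recently found the leading term of this count, with error $O(X^{1/6}\log X(\log\log X)^{9/2})$. The sextic discriminant was treated in \cite{MTTW}. Theorems covering all inertial orderings were known for abelian groups, for $S_3$ \cite{ST}, and, given suitable bounds for Hecke $L$-functions, for nilpotent groups of class two \cite{AB}.

The paper \cite{KLST} also gives the leading term for the $6$-torsion in narrow class groups $\mathrm{Cl}^+_d$ of quadratic fields, with error $O(X(\log\log X)^{7/2})$. We show that the $2$-part and the $3$-part are uncorrelated up to a power saving.

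\begin{theorem}\label{torsion}
Let $m^-=2$ and $m^+=4/3$. For some $\delta>0$, summing over fundamental discriminants,
$$\sum_{0<\pm d\le X}|\mathrm{Cl}^+_d[6]|=m^\pm\sum_{0<\pm d\le X}|\mathrm{Cl}^+_d[2]|+O(X^{1-\delta})=c_1^\pm X\log X+c_2^\pm X+O(X^{1-\delta})$$
for certain constants $c_1^\pm$ and $c_2^\pm$.
\end{theorem}

All three results come from a theorem on cubic fields. A \textit{collection of local specifications} $\Sigma$ gives a set $\Sigma_v$ of cubic \'etale $\Q_v$-algebras for each place $v$. Let $M$ be a squarefree multiple of $6$. We say that $\Sigma$ has \textit{level} $M$ if, for each $p\nmid M$, the set $\Sigma_p$ consists either of all algebras or of all those that are not totally ramified. Put
$$\mu(\Sigma_\infty)=\sum_{K_\infty\in\Sigma_\infty}\frac1{\Aut{K_\infty}},\qquad \mu(\Sigma_p)=\sum_{K_p\in\Sigma_p}\frac1{\Aut{K_p}\Disc_p(K_p)}.$$
Let $\Sigma_p^q$ be the set of ramified members of $\Sigma_p$ if $p\mid q$, and $\Sigma_p$ otherwise. Let $N(\Sigma;y,q)$ count the non-Galois cubic fields $K$ satisfying $\Sigma$ with $|D_K|\le y$ and $q\mid D_K$.

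\begin{theorem}\label{level}
There are absolute constants $\delta,B>0$ such that, for all $\Sigma$ of level $M$ and all $X\ge1$,
$$\sum_{\substack{q\le X^{1/2+\delta}\\ q\ \mathrm{squarefree},\ (q,M)=1}}\max_{y\le X}\Bigg|N(\Sigma;y,q)-\frac y2\,\mu(\Sigma_\infty)\prod_p\Big(1-\frac1p\Big)\mu(\Sigma^q_p)\Bigg|\ll M^BX^{1-\delta}.$$
\end{theorem}

Bhargava, Taniguchi, and Thorne \cite{BTT} reached moduli up to $X^{1/2-\epsilon}$. The authors of \cite{KLST} reached $X^{1/2}(\log X)^{-5}$, and remarked that getting to $X^{1/2}$ seems quite difficult. Our $\delta$ depends on an exponent from homogeneous dynamics, and we do not compute it.

\subsection{Notation}
Fields are counted up to isomorphism. We write $D_K$ for the discriminant of $K$, $K_v=K\otimes\Q_v$, and $\Disc_p$ for the $p$-part of a discriminant. The number of prime factors of $n$ is $\omega(n)$, and $\psi(q)=\prod_{p\mid q}(p+1)$. The letter $\epsilon$ denotes an arbitrarily small positive number, on which implied constants may depend. The value of $\delta$ may decrease from one occurrence to the next.

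\section{Setup}

For a non-Galois cubic field $K$, let $\chi_K$ be the character of its quadratic resolvent, and let $\pi_K$ be the representation with $L(s,\pi_K)=\zeta_K(s)/\zeta(s)$. Sextic $D_6$ fields correspond to pairs $(K,\chi)$ in which $\chi$ is a quadratic character other than $1$ and $\chi_K$. The conductor is that of $\pi_K\otimes\chi$, and the outer automorphism replaces $\chi$ by $\chi\chi_K$.

Suppose that $D_K$ is squarefree and that $\chi$ has conductor $q\mid D_K$. Then $C(L)=|D_K|$, and the automorphism exchanges $q$ with $|D_K|/q$. So the problem is essentially to sum $2^{\omega(D_K)}$ over cubic fields. For a function $r$ supported on squarefree integers, the hyperbola method gives
\begin{equation}\label{hyperbola}
\sum_{n\le Y}2^{\omega(n)}r(n)=r(1)+2\sum_{q<Y^{1/2}}\ \sum_{\substack{q^2<n\le Y\\ q\mid n}}r(n).
\end{equation}
Moduli of size $Y^{1/2}$ contribute to the secondary term, so they cannot be discarded.

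Let $V$ be the space of binary cubic forms $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$, with the Euclidean norm $|f|$ and Lebesgue measure on the coefficients. We call $f$ \textit{singular} if $\Disc f=0$. We use the following standard facts; see \cite{BST,TT}.
\begin{enumerate}
\item[(F1)] The $\GL_2(\Z)$-classes of irreducible $f\in V(\Z)$ correspond to orders in cubic fields, with the same discriminants and automorphism groups. The number of classes with $0<\pm\Disc f\le X$, weighted by $1/\Aut f$, is asymptotic to $C^\pm X$. Here $C^\pm=\zeta(2)/(2\Aut{K_\infty})$, with $K_\infty=\R^3$ or $\R\times\mathbb C$ according to the sign.
\item[(F2)] The set of $f\in V(\Z_p)$ giving the maximal order of $K_p$ is defined modulo $p^4$, and modulo $p^2$ if $p\ge5$. Its measure is $(1-p^{-1})(1-p^{-2})/(\Aut{K_p}\Disc_p(K_p))$.
\item[(F3)] For squarefree $e$, the number of classes with $0<|\Disc f|\le X$ and $e^2\mid\Disc f$ is $O(X^{1+\epsilon}/e^2)$. See \cite{BBP} or \cite[\S2]{KLST}.
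\end{enumerate}

The forms with a given multiple root modulo $q$ make up a lattice of index $q^2$, and we must count its points in a region of volume about $X$. When $q$ is near $X^{1/2}$, each lattice has about one such point, and Poisson summation gains nothing. However, after rescaling, these lattices are symplectic and form a periodic $\SL_2$-orbit of volume about $q$ in the space of symplectic lattices. Such orbits equidistribute at a polynomial rate by a theorem of Einsiedler, Margulis, Mohammadi, and Venkatesh \cite{EMMV}.

Counting points by equidistributing a Siegel transform is the strategy of Eskin, Margulis, and Mozes \cite{EMM}, and as in their work the transform is unbounded. We control the cusp by averaging over $q$: a short nonsingular vector has small discriminant, and $q$ must divide that discriminant.

Section 3 studies these lattices, and Section 4 proves Theorem \ref{level}. The other three theorems are deduced in Section 5.

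\section{The Symplectic Lattices}

The group $\SL_2$ acts on $V$ by $(gf)(x,y)=f((x,y)g)$ and preserves the form
$$\langle f,f'\rangle=f_0f_3'-\tfrac13f_1f_2'+\tfrac13f_2f_1'-f_3f_0'.$$
Let $\G$ be the symplectic group of this form. We call the lattices $hV(\Z)$, for $h\in\G(\R)$, \textit{symplectic}. Such a lattice $\Lambda$ has covolume $1$, contains its dual, and satisfies $\langle\Lambda,\Lambda\rangle\subseteq\frac13\Z$. Let $\lambda_1\le\dots\le\lambda_4$ be its successive minima, and let $n_\Lambda(R)$ be the number of its nonzero vectors of length at most $R$.

\begin{lemma}\label{compare}
If $\Lambda$ is symplectic and $0<\rho\le1\le R$, then $n_\Lambda(R)\ll R^4\rho^{-2}(1+n_\Lambda(\rho))$. In particular, $n_\Lambda(R)\ll R^4\rho^{-2}n_\Lambda(\rho)$ if $\lambda_1\le\rho$, and $n_\Lambda(R)\ll R^4\rho^{-2}$ if $\lambda_1\ge\rho/2$.
\end{lemma}
\begin{proof}
Three independent vectors cannot be mutually orthogonal, so $\lambda_3\gg1$. For every $R>0$ we have $1+n_\Lambda(R)\asymp\prod_i\max(1,R/\lambda_i)$. The factors with $i=3,4$ are $O(R)$, and the other two are at most $(R/\rho)\max(1,\rho/\lambda_i)$.
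\end{proof}

In Sections 3 and 4, $q$ is always squarefree and prime to $6$. For $r\in\mathbb P^1(\Z/q\Z)$, let $V_{q,r}$ be the lattice of integral forms that vanish to order at least two at $r$ modulo every $p\mid q$. The group $\SL_2(\Z)$ permutes these $\psi(q)$ lattices transitively, and
$$V_{q,(0:1)}=\tau V(\Z),\qquad\tau=\mathrm{diag}(1,1,q,q).$$
Since $\tau$ multiplies the alternating form by $q$, the lattice
$$\Lambda(q,r,g)=q^{-1/2}gV_{q,r}\qquad(g\in\SL_2(\R))$$
is symplectic. We call its vector $q^{-1/2}gf$ singular, reducible, or irreducible when $f$ is.

Let $\nu_q(f)$ be the number of $r$ with $f\in V_{q,r}$. It is multiplicative in $q$. We have $\nu_p(f)=p+1$ if $p\mid f$, and otherwise $\nu_p(f)$ is $1$ or $0$ according as $p$ divides $\Disc f$ or not. Hence, if $f$ is nonsingular and has content $k$,
\begin{equation}\label{divisor}
\sum_q\nu_q(f)\ll k\,|\Disc f|^\epsilon.
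\end{equation}

\subsection{Short Vectors}
Choose a fundamental domain $\F$ for $\SL_2(\R)/\SL_2(\Z)$ inside a Siegel set, and normalize Haar measure so that $\F$ has measure $1$. Each $g\in\F$ is the product of an element of a fixed compact set and $\mathrm{diag}(t_g,t_g^{-1})$, where $t_g\gg1$. The set where $t_g>t$ has measure $O(t^{-2})$, and
\begin{equation}\label{box}
|gf|\le W\quad\Longrightarrow\quad f_0\ll Wt_g^{-3},\quad f_1\ll Wt_g^{-1},\quad f_2\ll Wt_g,\quad f_3\ll Wt_g^3.
\end{equation}
For $Q\ge1$, write $\int^*$ for $\sum_{Q\le q<2Q}\sum_r\int_\F dg$. Its total mass is $O(Q^2)$.

\begin{lemma}\label{short}
Let $\rho>0$, $t\ge1$, and $W=\rho Q^{1/2}$. Counting nonzero vectors of length at most $\rho$ in $\Lambda(q,r,g)$, we have
\begin{enumerate}
\item[(a)] $\int^*\#\{\text{nonsingular vectors}\}\ll W^{4+\epsilon}$;
\item[(b)] $\int^*_{t_g>t}\#\{\text{irreducible vectors}\}\ll t^{-2}W^{4+\epsilon}$;
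\item[(c)] $\int^*_{t_g\le t}\#\{\text{nonsingular reducible vectors}\}\ll(t^3W)^{3+\epsilon}$;
\item[(d)] $\int^*_{t_g\le t}\#\{\text{singular vectors}\}\ll t^6QW^2$.
\end{enumerate}
If \textup{(d)} is restricted to triples for which $V_{q,r}$ contains an irreducible $f$ with $|gf|\le T$, then its bound may be multiplied by $(t^3T/Q)^{1/2}$.
\end{lemma}
\begin{proof}
We first count the forms with $|gf|\ll W$ without the weight $\sum_q\nu_q(f)$. By (\ref{box}), there are $O(W^4)$ with $f_0\ne0$. Forms with $f_0=0$ and $f_1\neq0$ occur only when $t_g\ll W$. There are $O(W^3t_g^3)$ of them, and this integrates to $O(W^4)$. Forms with $f_0=f_1=0$ are singular, and irreducible forms have $f_0\ne0$. This gives (a) and (b) without the weight.

If $t_g\le t$, then $|f|\ll t^3W$. There are $O(Y^{3+\epsilon})$ reducible forms with $|f|\le Y$. Indeed, either $f_0f_3=0$, or the coefficients of a primitive linear factor divide $f_0$ and $f_3$, and this factor together with $f_0,f_1,f_3$ determines $f_2$. This gives (c) without the weight. To restore the weight, apply these counts to $f/k$ for each content $k$, use (\ref{divisor}), and sum over $k$.

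For (d), write a nonzero singular form as $w=k\ell_1^2\ell_2$, with $k\ge1$ and $\ell_1,\ell_2$ primitive linear forms. Then $|w|\asymp k|\ell_1|^2|\ell_2|$, so for given $k$ and $\ell_1$ there are $O(t^6W^2k^{-2}|\ell_1|^{-4})$ choices of $\ell_2$. Also $\nu_q(w)=\psi((q,k))$, whose sum over $q<2Q$ is $O(Qk^\epsilon)$. The total is therefore
$$\ll t^6QW^2\sum_{k,\ell_1}k^{-2+\epsilon}|\ell_1|^{-4}\ll t^6QW^2.$$

Finally, suppose that $V_{q,r}$ contains both $w$ and an irreducible $f$ with $|gf|\le T$. Let $z\in\Z^2$ be a primitive zero of $\ell_1$. Then $r\equiv z$ modulo $q/(q,k)$, so this number divides $f(z)$. Since $0<|f(z)|\ll t^3T|\ell_1|^3$, we have $k|\ell_1|^3t^3T/Q\gg1$. Insert the square root of this quantity into the last sum, which still converges.
\end{proof}

\subsection{Equidistribution}
Let $\mathcal X=\G(\A)/\G(\Q)$, with its invariant probability measure, and let $\mathbf K\subset\G(\A_f)$ be the stabilizer of $V(\widehat\Z)$. By strong approximation, each $x\in\mathcal X$ determines a symplectic lattice
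$$\Lambda(x)=x_\infty\{v\in V(\Q):x_fv\in V(\widehat\Z)\}.$$
The Siegel--Weil mean value formula \cite{Weil} states that, for every Schwartz--Bruhat function $\Theta$,
\begin{equation}\label{siegel}
\int_{\mathcal X}\ \sum_{0\ne v\in V(\Q)}\Theta(xv)\,dx=\int_{V(\A)}\Theta.
\end{equation}
Fix a bounded open neighborhood $\mathcal U$ of the identity in $\G(\R)$, and give $\SL_2(\A)$ the Haar measure for which $\SL_2(\A)/\SL_2(\Q)$ has mass $1$. The next statement is \cite[Theorem 1.5]{EMMV} for our group, with the quotients written on the other side.

\begin{theorem}[Einsiedler, Margulis, Mohammadi, Venkatesh]\label{emmv}
There are $\kappa>0$ and a Sobolev norm $\mathcal S$ on $C_c^\infty(\mathcal X)$ with the following property. Let $\iota:\SL_2\to\G$ be an embedding over $\Q$ whose image is a maximal algebraic subgroup, and let $x_0\in\G(\A)$. Let $\mathrm{vol}^{-1}$ be the measure of $\{h\in\SL_2(\A):x_0\iota(h)x_0^{-1}\in\mathcal U\times\mathbf K\}$. Then, uniformly in $\iota$ and $x_0$,
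$$\int_{\SL_2(\A)/\SL_2(\Q)}J(x_0\iota(h))\,dh=\int_{\mathcal X}J+O\big(\mathrm{vol}^{-\kappa}\mathcal S(J)\big).$$
\end{theorem}

The norm $\mathcal S$ is an $L^2$ Sobolev norm of fixed order, weighted by fixed powers of the level and of the height \cite[Appendix A]{EMMV}. The height of $x$ is comparable to the reciprocal of the least norm of a nonzero endomorphism of $\Lambda(x)$ in the Lie algebra, so it is $\ll\lambda_4/\lambda_1\ll\lambda_1^{-4}$. Suppose that $J$ is supported where $\lambda_1\ge\rho/2$ and is invariant under the principal congruence subgroup of level $m$ in $\mathbf K$. Then $\mathcal S(J)$ is at most $O((m/\rho)^{O(1)})$ times the supremum of the Lie derivatives of $J$ up to a fixed order.

We now fix the following data.
\begin{itemize}
\item Numbers $2\le P\le T$ and a positive integer $m\le P$.
\item A $\GL_2(\Z)$-invariant function $\Phi:V(\Z/m\Z)\to[0,1]$, with mean $\overline\Phi$.
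\item A smooth function $\phi$ supported in the unit ball of $V(\R)$, vanishing on singular forms, whose derivatives of order $j\ge0$ are $O_j(P^j)$.
\end{itemize}
For $(q,m)=1$, put
$$F(q,r,g)=\sum_{f\in V_{q,r}}\Phi(f)\phi(gf/T).$$
Choose a smooth $b:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $0<\rho\le1$, define the cutoff
$$\Omega(\Lambda)=\prod_{0\ne v\in\Lambda}b(|v|/\rho).$$
It vanishes if $\lambda_1\le\rho/2$ and equals $1$ if $\lambda_1\ge\rho$. On its support only $O(1)$ factors differ from $1$, so its Lie derivatives of any fixed order are $O(1)$.

\begin{lemma}\label{equi}
There is an absolute constant $B_0$ such that, for $(q,m)=1$ and $R\ge\max(1,Tq^{-1/2})$,
$$\frac1{\psi(q)}\sum_r\int_\F F(q,r,g)\,\Omega(\Lambda(q,r,g))\,dg=\overline\Phi\,\frac{T^4}{q^2}\int\phi+O\Big(R^4\rho^2+(PR/\rho)^{B_0}q^{-\kappa}\Big).$$
\end{lemma}
\begin{proof}
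Take $\iota(h)=\tau^{-1}h\tau$, and let $x_0$ be $q^{-1/2}\tau$ at the real place and $1$ at the finite places. As an $\SL_2$-module, the Lie algebra of $\G$ is $\mathrm{Sym}^2V\cong\mathrm{Sym}^2\oplus\mathrm{Sym}^6$. Thus $\iota(\SL_2)$ is a maximal connected subgroup. It is its own normalizer, because it has no outer automorphisms and contains its centralizer $\{\pm1\}$. Hence it is maximal.

We next find the volume. At the real place, $x_0\iota(h)x_0^{-1}=h$ does not depend on $q$. At the finite places, $\iota(h)\in\mathbf K$ exactly when $h$ preserves $\tau V(\widehat\Z)$. Applying $h=(h_{ij})$ to $x^3$ and $qy^3$ shows that this happens exactly when $h\in\SL_2(\widehat\Z)$ and $q\mid h_{21}$. So $\mathrm{vol}\asymp\psi(q)\ge q$.

Define $\Theta$ by $\Theta_\infty(v)=\phi(q^{1/2}v/T)$ and $\Theta_f(v)=1_{V(\widehat\Z)}(v)\Phi(\tau v)$, and put $\widehat\Theta(x)=\sum_{v\ne0}\Theta(xv)$. The set $\F\times\SL_2(\widehat\Z)$ is a fundamental domain for $\SL_2(\A)/\SL_2(\Q)$. For $h=(g,h_f)$ in this set, we have $h_f^{-1}\tau V(\widehat\Z)\cap V(\Q)=V_{q,r}$, and $r$ is uniformly distributed as $h_f$ varies. Since $\Phi$ is invariant under $\SL_2(\widehat\Z)$, the substitution $f=\tau v$ gives
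$$\widehat\Theta(x_0\iota(h))=F(q,r,g),\qquad\Lambda(x_0\iota(h))=\Lambda(q,r,g).$$
The left side of the lemma is therefore the orbit integral of $J=\widehat\Theta\,\Omega$.

This function has compact support by Mahler's criterion, and it has level $m$. On its support, $\widehat\Theta$ has $O(R^4\rho^{-2})$ nonzero terms by Lemma \ref{compare}. So its derivatives of order $j$ are $O(P^jR^4\rho^{-2})$, and $\mathcal S(J)\ll(PR/\rho)^{B_0}$. By Theorem \ref{emmv}, it remains to evaluate $\int_{\mathcal X}J$.

Since $\tau$ is invertible modulo $m$, formula (\ref{siegel}) gives $\int_{\mathcal X}\widehat\Theta=\overline\Phi\,T^4q^{-2}\int\phi$. By Lemma \ref{compare} and (\ref{siegel}) again,
$$\int_{\mathcal X}|\widehat\Theta|(1-\Omega)\ll R^4\rho^{-2}\int_{\mathcal X}n_{\Lambda(x)}(\rho)\,dx\ll R^4\rho^2.\qedhere$$
\end{proof}

\section{Counting Cubic Fields with Local Conditions}

We begin with a smooth count of irreducible forms, keeping the data $P,T,m,\Phi,\phi$ of Section 3.

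\begin{prop}\label{smooth}
There are absolute constants $\delta_1,B_1>0$ such that
$$\sum_{\substack{q\le PT^2\\(q,m)=1}}\Bigg|\int_\F\sum_{f\ \mathrm{irreducible}}\nu_q(f)\Phi(f)\phi(gf/T)\,dg-\overline\Phi\,\frac{\psi(q)}{q^2}T^4\int\phi\,\Bigg|\ll P^{B_1}T^{4-\delta_1}.$$
\end{prop}
\begin{proof}
Fix $\eta=\min(1/30,\kappa/(2B_0+2))$. It suffices to treat a range $Q\le q<2Q$ with $Q\le PT^2$. Put $U=TQ^{-1/2}$, so that $U^4Q^2=T^4$. Split $F=F^\irr+F^\red$ according to whether $f$ is irreducible. Only nonsingular vectors of length at most $U$ occur, and the integral in the statement is $\sum_r\int_\F F^\irr$.

\smallskip
\textit{Case 1: $U\ge T^\eta$.} Put $t=T^{\eta/4}$. By Lemma \ref{short}(b), the region $t_g>t$ contributes $O(T^{4+\epsilon}t^{-2})$, both to the integrals and to the main terms. On the region $t_g\le t$, Lemma \ref{short}(c) allows us to replace $F^\irr$ by $F$ at a cost of $O((t^3T)^{3+\epsilon})$.

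Now apply Poisson summation on $\Lambda=\Lambda(q,r,g)$. The weight $\Phi$ is periodic modulo $m\Lambda$ with mean $\overline\Phi$, and the dual of $m\Lambda$ lies in $m^{-1}\Lambda$. Also $\widehat\phi(\xi)\ll(1+|\xi|/P)^{-5}$. Hence
$$F(q,r,g)=\overline\Phi\,\frac{T^4}{q^2}\int\phi+O\Big(U^4\sum_{i\ge0}2^{-5i}n_\Lambda(2^iP^2/U)\Big).$$
By Lemma \ref{short}(a) and (d), the integral $\int^*_{t_g\le t}$ of the error is $O(P^9T^{4+\epsilon}t^6U^{-2})$. The total error in this case is $O(P^9T^{4-\eta/2+\epsilon})$.

\smallskip
\textit{Case 2: $U<T^\eta$.} Then $Q>T^{2-2\eta}$. Take $\rho=T^{-\eta}$ and $R=\max(1,U)$, and note that $R\le T^\eta$ and $R^4Q^2\le P^2T^4$. Write
$$F^\irr=F\Omega+F^\irr(1-\Omega)-F^\red\Omega.$$
By Lemma \ref{equi}, the first term gives the main terms, with total error
$$\ll Q^2\big(R^4\rho^2+P^{B_0}T^{2B_0\eta-\kappa}\big)\ll P^{B_0+2}T^4\rho^2.$$

For the second term, the region $t_g>\rho^{-1}$ contributes $O(T^{4+\epsilon}\rho^2)$ by Lemma \ref{short}(b). Elsewhere the term vanishes unless $\lambda_1\le\rho$ and $V_{q,r}$ contains an irreducible $f$ with $|gf|\le T$. In that case it is $O(R^4\rho^{-2}n_\Lambda(\rho))$ by Lemma \ref{compare}. Lemma \ref{short}(a) and the refined form of (d) bound this contribution by
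$$\ll R^4\rho^{-2}\,Q^2T^\epsilon\Big(\rho^4+\rho^{-4}(\rho^{-3}T/Q)^{1/2}\Big)\ll P^2T^{4+\epsilon}\rho^2,$$
where we used $\eta\le1/30$.

For the third term, the region $t_g\le\rho^{-2}$ contributes $O((\rho^{-6}T)^{3+\epsilon})=O(T^{4+\epsilon}\rho^2)$ by Lemma \ref{short}(c). The remaining region has mass $O(Q^2\rho^4)$, and the term is $O(R^4\rho^{-2})$ there by Lemma \ref{compare}. So it contributes $O(P^2T^4\rho^2)$.

Summing over dyadic $Q$ proves the proposition with $\delta_1=\eta/3$.
\end{proof}

Next we pass to a sharp cutoff. Let $S^\pm(y;q,\Phi)$ be the sum of $\nu_q(f)\Phi(f)/\Aut f$ over the classes of irreducible forms with $0<\pm\Disc f\le y$.

\begin{lemma}\label{sharp}
There are absolute constants $\delta_2,B_2>0$ such that
$$\sum_{\substack{q\le X^{1/2+\delta_2}\\(q,m)=1}}\max_{y\le X}\Big|S^\pm(y;q,\Phi)-C^\pm\,\overline\Phi\,\frac{\psi(q)}{q^2}\,y\Big|\ll m^{B_2}X^{1-\delta_2}.$$
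\end{lemma}
\begin{proof}
By (F1) and (\ref{divisor}), we have $\sum_qS^\pm(y;q,\Phi)\ll y^{1+\epsilon}$. So we may assume that $X$ is large and $m\le X^{1/10}$.

The group $\SL_2(\R)$ is transitive on each nonzero level set of $\Disc$. Thus $\int_{\SL_2(\R)}\phi(gv)\,dg=\Psi(\Disc v)$ for some function $\Psi$. Unfolding shows that the integral in Proposition \ref{smooth} is
$$2\sum_{[f]\ \mathrm{irreducible}}\frac{\nu_q(f)\Phi(f)}{\Aut f}\Psi(\Disc f/T^4).$$
If $\Psi$ is supported on one side of $0$, then $\int\phi$ is a constant multiple of $\int\Psi$, by invariance and homogeneity of Lebesgue measure. Comparing the case $q=m=1$ with (F1) identifies this constant as $2C^\pm$.

Fix a small $c>0$. Every smooth $\Psi$ supported in $\pm[c,4c]$ arises in this way, from a $\phi$ with comparable derivatives. To see this, fix $\phi_1\ge0$ whose transform $\Psi_1$ is positive on that interval, and take $\phi=\phi_1\cdot(\Psi/\Psi_1)\circ\Disc$.

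Let $\Delta$ be a small power of $X$, and sum over $q\le\Delta X^{1/2}$. Since $S^\pm$ increases with $y$, we may restrict $y$ to the $O(\Delta)$ multiples of $X/\Delta$, with total error $O(X^{1+\epsilon}/\Delta)$. Fix one such $y$. Discriminants of size $O(X/\Delta^2)$ contribute $O(X^{1+\epsilon}/\Delta^2)$. The indicator function of the remaining range lies between two sums of $O(\log X)$ functions $\Psi(\cdot/T^4)$ as above. We can arrange that $X/\Delta^2\ll T^4\ll X$, that $\Psi^{(j)}\ll_j\Delta^{2j}$, and that the integrals of the two sums differ by $O(X/\Delta^2)$. Proposition \ref{smooth} with $P\asymp m\Delta^2$ now gives the total error
$$\ll X^{1+\epsilon}/\Delta+\Delta(m\Delta^2)^{B_1}X^{1-\delta_1/4+\epsilon}.$$
This is acceptable if $\Delta$ is a small enough power of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
We may fix the sign of the discriminant. Let $\Phi_M$ be the indicator function of the forms that give the maximal order of a member of $\Sigma_p$ for every $p\mid M$. For $p\nmid M$, let $\mathcal W_p$ be the set of forms that fail this condition at $p$. It is defined modulo $p^2$, and its members satisfy $p^2\mid\Disc f$. Put $\mathcal W_e=\bigcap_{p\mid e}\mathcal W_p$.

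A maximal form is primitive, so $\nu_q(f)$ is then the indicator of $q\mid\Disc f$. We therefore have to sum
$$\nu_q\Phi_M\sum_{(e,M)=1}\mu(e)1_{\mathcal W_e}$$
over classes of irreducible forms. This includes the cyclic cubic fields. There are $O(X^{1/2})$ of those, each occurring for $O(X^\epsilon)$ moduli, so they can be ignored.

Let $E\ge1$ be a parameter. If $f\in\mathcal W_e$ has content $k$, then $(e/(e,k))^2$ divides $\Disc(f/k)$. By (\ref{divisor}) and (F3), the terms with $e>E$ contribute, after summing over $q$,
$$\ll X^{1+\epsilon}\sum_{e>E}\sum_{k\ge1}\frac{(e,k)^2}{k^3e^2}\ll X^{1+\epsilon}E^{-1+\epsilon}.$$
For $e\le E$, write $q=q_0q_1$ with $q_0=(q,e)$. Apply Lemma \ref{sharp} to the sum over $q_1$, with $m=M^4e^2$ and $\Phi=\Phi_M1_{\mathcal W_e}\nu_{q_0}/\psi(q_0)$. Summed over $e$ and $q_0$, the errors are $O((ME)^{O(1)}X^{1-\delta_2})$. The main term is $C^\pm y$ times the sum over $e\le E$ of $\mu(e)$ times the mean of $\nu_q\Phi_M1_{\mathcal W_e}$.

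The means of $1_{\mathcal W_p}$ and $\nu_p1_{\mathcal W_p}$ are $O(p^{-2})$, and the mean of $\nu_p$ is $(p+1)/p^2$. So extending the main terms to all $e$ costs $O(X^{1+\epsilon}E^{-1+\epsilon})$ in total. By (F2), the completed main term is
$$C^\pm y\prod_p(1-p^{-1})(1-p^{-2})\mu(\Sigma_p^q),$$
which is the stated one. Take $E$ to be a small power of $X$.
\end{proof}

\section{Proving Theorems \ref{conductor}, \ref{heights}, and \ref{torsion}}

Call a collection $\Sigma$ of level $M$ \textit{rigid} if it has the following three properties. It specifies a single algebra $K_v$ at each $v\mid M\infty$. This algebra is ramified for every prime $p\ge5$ dividing $M$. Total ramification is excluded at all $p\nmid M$.

Put $D_\Sigma=\prod_{p\mid M}\Disc_p(K_p)\le M^5$, and let $h_\Sigma(n)$ count the non-Galois cubic fields satisfying $\Sigma$ with $|D_K|=D_\Sigma n$. Define
$$r_\Sigma(n)=h_\Sigma(n)-\kappa_\Sigma\,\mu^2(nM),\qquad\kappa_\Sigma=\frac12\prod_{v\mid M\infty}\frac1{\Aut{K_v}}.$$
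This function is supported on squarefree $n$ prime to $M$. Below we use the convention $0^0=1$.

\begin{lemma}\label{rigid}
Let $\alpha\in\{0,1,2\}$ and $\eta>0$. There is $\delta>0$ such that the series $R_\Sigma(s)=\sum_n\alpha^{\omega(n)}r_\Sigma(n)n^{-s}$ are holomorphic for $\re s>1-\delta$, and in this region
$$\sum_{\Sigma\ \mathrm{rigid}}M^{-1-\eta}|R_\Sigma(s)|\ll|s|.$$
\end{lemma}
\begin{proof}
For squarefree $q$ prime to $M$, we have
$$\sum_{n\le y,\ q\mid n}\mu^2(nM)=\frac yq\prod_{p\mid qM}\Big(1-\frac1p\Big)\prod_{p\nmid qM}\Big(1-\frac1{p^2}\Big)+O\big((qM)^\epsilon(1+y/q)^{1/2}\big).$$
After multiplication by $\kappa_\Sigma$, the main term is that of $N(\Sigma;D_\Sigma y,q)$ in Theorem \ref{level}. Hence
$$\sum_{q\le Y^{1/2}}\max_{y\le Y}\Big|\sum_{n\le y,\ q\mid n}r_\Sigma(n)\Big|\ll M^{O(1)}Y^{1-\delta}.$$
It follows that $E_\Sigma(Y)=\sum_{n\le Y}\alpha^{\omega(n)}r_\Sigma(n)$ is $O(M^{O(1)}Y^{1-\delta})$. For $\alpha=2$ this uses (\ref{hyperbola}), and otherwise it uses only $q=1$.

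We also need a bound that is efficient in $M$. Consider the levels $M\asymp M_0$, each of which carries $O(M^\epsilon)$ rigid collections. Let $c$ be the product of the primes $p\ge5$ at which $\Sigma$ is totally ramified. The fields counted in $E_\Sigma(Y)$ have $c^2\mid D_K$ and $|D_K|\ll cM_0Y$, and each occurs for $O((M_0Y)^\epsilon)$ collections. Summing (F3) over $c$ gives $\sum_{M\asymp M_0}|E_\Sigma(Y)|\ll(M_0Y)^{1+\epsilon}$.

A weighted geometric mean of the two bounds is $O(M_0^{1+\eta/2}Y^{1-2\delta})$, for a smaller $\delta$ depending on $\eta$. The lemma follows by partial summation in $Y$ and summation over dyadic $M_0$.
\end{proof}

\subsection{Weighted Sums over Cubic Fields}
Let $\alpha,\beta\in\{0,1,2\}$. By \textit{weights of type} $(\alpha,\beta)$ we mean functions $w_p(K_p,s)$, holomorphic and bounded for $\sigma=\re s>1/2$, with the following property. For $p\ge5$, the weight depends only on whether $K_p$ is unramified, partially ramified, or totally ramified. In these three cases it equals
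$$1,\qquad\alpha p^{-s}+O(p^{-\theta\sigma}),\qquad\beta p^{-s}+O(p^{-\theta\sigma}),$$
for a fixed $\theta\in(1,2]$.

It is convenient to use a second variable $u$ in place of $s$ whenever $p\ge5$ and $K_p$ is totally ramified. With this convention, and with $K$ running over non-Galois cubic fields, put
$$Z^\pm(s,u)=\sum_{\pm D_K>0}\ \prod_pw_p(K_p),\qquad Z_*^\pm(s,u)=\frac1{2\Aut{K_\infty}}\prod_p\sum_{K_p}\frac{w_p(K_p)}{\Aut{K_p}}.$$
For $p\ge5$, the sum of $1/\Aut{K_p}$ over each of the three ramification types is $1$. So $Z_*^\pm$ is $\zeta(s)^\alpha\zeta(u)^\beta$ times a product that is absolutely convergent and bounded for $\re s,\re u>1-\delta$.

\begin{lemma}\label{difference}
For some $\delta>0$, the function $Z^\pm-Z_*^\pm$ is holomorphic and $O(|s|)$ for $\re s>1-\delta$ and $\re u>2$. If $\beta=0$, the same holds for $\re s,\re u>1-\delta$.
\end{lemma}
\begin{proof}
For $p\ge5$ write $w_p=w_p^0+v_p$, where $w_p^0$ is $1$, $\alpha p^{-s}$, or $0$ in the three cases. Put $v_p=w_p$ for $p=2,3$. In the stated regions, $v_p\ll p^{-1-2\eta}$ for some $\eta>0$.

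Expand both products according to the set of primes at which $v_p$ is chosen. With $c_\Sigma=\prod_{p\mid M}v_p(K_p)\ll M^{-1-\eta}$, and $\Sigma$ running over rigid collections of the given sign, we get
$$Z^\pm=\sum_\Sigma c_\Sigma\sum_n\frac{\alpha^{\omega(n)}h_\Sigma(n)}{n^s},\qquad Z_*^\pm=\sum_\Sigma c_\Sigma\kappa_\Sigma\prod_{p\nmid M}(1+\alpha p^{-s}).$$
The difference is $\sum_\Sigma c_\Sigma R_\Sigma(s)$, so Lemma \ref{rigid} applies.
\end{proof}

We will repeatedly use the following Tauberian theorem \cite[Appendix A]{CLT}. Suppose that a Dirichlet series $\mathcal D(s)$ with nonnegative coefficients continues to $\re s>1-\delta$, with polynomial growth and with its only pole at $s=1$. Then its counting function is $\operatorname{Res}_{s=1}\mathcal D(s)X^s/s+O(X^{1-\delta'})$ for some $\delta'>0$.

\subsection{The Conductor and the $6$-Torsion}
\begin{proof}[Proof of Theorem \ref{conductor}]
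Let $\mathcal D(s)$ be the sum of $\mathrm{cond}(\pi_K\otimes\chi)^{-s}$ over all $K$ and all $\chi$ with $\chi^2=1$. The restrictions $\chi_p$ of $\chi$ to the groups $\Z_p^\times$ can be chosen independently, and they determine the conductor. So the sum over $\chi$ is $\prod_pw_p'(K_p,s)$, where $w_p'$ is the sum over $\chi_p$ of the local conductor raised to the power $-s$.

The values are listed below, with $x=p^{-s}$. The mass is the sum of $1/\Aut{K_p}$ over the algebras in the row.
\begin{center}
\begin{tabular}{|c|l|c|c|}
\hline
$p$ & $K_p$ & mass & $w'_p$\\ \hline
odd & unramified & $1$ & $1+x^2$\\
odd & partially ramified & $1$ & $2x$\\
$\ge5$ & totally ramified & $1$ & $2x^2$\\
$3$ & totally ramified, $\Disc_3=3^3,\,3^4,\,3^5$ & $2,\,2,\,3$ & $2x^3,\,2x^4,\,2x^5$\\
$2$ & unramified & $1$ & $1+x^4+2x^6$\\
$2$ & partially ramified, $\Disc_2=4$ & $1$ & $2x^2+2x^6$\\
$2$ & partially ramified, $\Disc_2=8$ & $2$ & $2x^3+2x^5$\\
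$2$ & totally ramified & $1$ & $x^2+x^4+2x^6$\\ \hline
\end{tabular}
\end{center}
At $3$, a tame twist does not change the conductor in the totally ramified case, since wild inertia fixes no vector. At $2$, the four characters $\chi_2$ have conductors $1,4,8,8$, and $\pi_K$ restricts on inertia to a sum of two characters. Adding the rows with their masses gives $A_p(s)$.

Dividing $w'_p$ by $1+p^{-2s}$ for $p\ge5$ gives weights of type $(2,0)$. Since $\frac1{12}+\frac14=\frac13$, Lemma \ref{difference} shows that $\mathcal D(s)-\frac13\zeta(s)^2A(s)$ is holomorphic and $O(|s|)$ for $\re s>1-\delta$. The Tauberian theorem gives the counting function
$$\tfrac13X\big(A(1)(\log X+2\gamma_0-1)+A'(1)\big)+O(X^{1-\delta}).$$
It remains to remove $\chi=1$ and $\chi=\chi_K$. Both give the conductor $|D_K|$, so each contributes $X/(3\zeta(3))+O(X^{1-\delta})$ by Theorem \ref{level}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
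By genus theory and class field theory,
$$|\mathrm{Cl}_d^+[2]|=2^{\omega(d)-1},\qquad|\mathrm{Cl}_d^+[6]|=2^{\omega(d)-1}+2^{\omega(d)}\#\{K:D_K=d\}.$$
Put $I(s)=(1+2\cdot4^{-s}+4\cdot8^{-s})\prod_{p>2}(1+2p^{-s})$. Factoring $d$ into prime discriminants, and including $d=1$, gives
$$\sum_{\pm d>0}\frac{2^{\omega(d)-1}}{|d|^s}=\frac14I(s)\pm\frac14(1-2\cdot4^{-s})\prod_{p>2}\big(1+2\chi_{-4}(p)p^{-s}\big).$$
The last term is holomorphic with polynomial growth for $\re s>3/4$, and $I$ has a double pole at $1$.

Now take $w_p=1$, $2\Disc_p(K_p)^{-s}$, or $0$ for the three ramification types, at every $p$. Then $Z^\pm=\sum_{\pm d>0}2^{\omega(d)}\#\{K:D_K=d\}|d|^{-s}$, while $Z_*^+=I/12$ and $Z_*^-=I/4$. By Lemma \ref{difference}, the series for the $6$-torsion has the same polar part as $\frac14m^\pm I(s)$. Apply the Tauberian theorem to both series.
\end{proof}

\subsection{Arbitrary Heights}
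When $\beta>0$, we also need to continue in the variable $u$. Shankar and Thorne \cite{ST} likewise play a count of binary cubic forms against a count with fixed quadratic resolvent. We join the two continuations by Bochner's tube theorem, as Alberts and Bucur do in \cite{AB}.

\begin{lemma}\label{general}
Suppose that the weights have type $(\alpha,\beta)$ and are positive for real $s$. Put $Z=Z^++Z^-$. Then $Z(s,s)$ continues to some half-plane $\re s>1-\delta$ with polynomial growth. It is holomorphic except possibly at $s=1$, where the order of its pole is exactly $\beta+\max(\alpha,\beta)$.
\end{lemma}
\begin{proof}
For $\beta=0$ this follows from Lemma \ref{difference}. If $\alpha=0$ as well, the proof of that lemma shows that $Z(1,1)$ is a convergent sum of positive terms. So assume $\beta\ge1$.

\smallskip
\textit{Fixing the resolvent.} Let $Z_d$ be the part of $Z$ with quadratic resolvent of discriminant $d$. Put $\mathcal M=\mathbb F_3(\chi_d)$, whose Cartier dual is $\mathcal M^*=\mathbb F_3(\chi_{-3d})$. A class in $H^1$ of either module determines a cubic \'etale algebra. The fields in $Z_d$ correspond to the pairs $\pm x$ of nonzero classes in $H^1(\Q,\mathcal M)$.

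With $w_\infty=1$ and $\re u$ large, the Poisson formula coming from Poitou--Tate duality \cite{AO} reads
$$\sum_{x\in H^1(\Q,\mathcal M)}\prod_vw_v(x)=\frac{|H^0(\Q,\mathcal M)|}{|H^0(\Q,\mathcal M^*)|}\sum_{y\in H^1(\Q,\mathcal M^*)}\prod_v\widehat w_v(y).$$
Here $\widehat w_v(y)=|H^0(\Q_v,\mathcal M)|^{-1}\sum_{x\in H^1(\Q_v,\mathcal M)}w_v(x)\langle x,y\rangle_v$, using the local Tate pairing. In the present case this is essentially the formula of Cohen and Thorne \cite{CT}.

If $p\ge5$ divides $d$, the local cohomology vanishes and $\widehat w_p\ll p^{-\re s}$. If $p\nmid6d$, let $t_p=\beta p^{-u}+O(p^{-\theta\re u})$ be the weight of a ramified class. Then
$$\widehat w_p(y)=(1-t_p)1_{y\text{ unramified at }p}+t_p\,|H^0(\Q_p,\mathcal M^*)|\,1_{y\text{ trivial at }p}.$$
So only classes $y$ unramified outside $6$ contribute, and their algebras $K_y$ have $|D_{K_y}|\asymp|d|$. For these classes, $\widehat w_p(y)=1+t_pa_y(p)$, where $a_y(p)$ is the $p$-th coefficient of $L_y(u)=\zeta_{K_y}(u)/\zeta(u)$. Consequently, for $\re s,\re u>1-\delta$,
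\begin{equation}\label{resolvent}
Z_d(s,u)=G_d(s,u)+\sum_yG_{d,y}(s,u)L_y(u)^\beta,
\end{equation}
where $G_d$ and $G_{d,y}$ are holomorphic and $O(|d|^{-\re s+\epsilon})$. The term $G_d$ comes from removing $x=0$.

The function $L_y$ is entire if $y\ne0$, and $L_0(u)=\zeta(u)L(u,\chi_{-3d})$. For $d=-3$ the sum over $y$ is finite, $L_0=\zeta^2$, and $G_{-3,0}(1,1)>0$. Thus $Z_{-3}(s,s)$ has a pole of order exactly $2\beta$.

\smallskip
\textit{Summing over $d\ne-3$.} We claim that, for $\re u>1-\delta$,
\begin{equation}\label{lindelof}
\sum_{|d|\le Y,\ d\ne-3}\ \sum_y\Big|\frac{u-1}{u}L_y(u)\Big|^\beta\ll Y^{1+\epsilon}|u|^{O(1)}.
\end{equation}
By (F1), the sum has $O(Y)$ terms. Apart from the factor $\zeta(u)$, they are $L$-functions of cuspidal representations of $\GL_1$ or $\GL_2$ of conductor $O(Y)$, each occurring at most twice. If $|\operatorname{Im}u|>Y/2$, the convexity bound proves the claim.

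Otherwise we use the zero density estimate of \cite{HT}. It implies that these $L$-functions have in total $O(Y^{c(1-\sigma)+\epsilon})$ zeros with real part at least $\sigma$ and imaginary part at most $Y$ in absolute value, where $c$ is absolute. For small $\delta$, all but $O(Y^{1/2})$ of them therefore have no such zero with $\sigma=1-2\delta$. These are $O(Y^\epsilon)$ at $u$, by the Borel--Carath\'eodory and three circles theorems. The convexity bound suffices for the others, and this proves (\ref{lindelof}).

\smallskip
\textit{Joining the two regions.} Put
$$\widetilde Z(s,u)=\Big(\frac{s-1}s\Big)^\alpha\Big(\frac{u-1}u\Big)^\beta\big(Z-Z_{-3}\big)(s,u).$$
By Lemma \ref{difference}, this is holomorphic with polynomial growth for $\re s>1-\delta$, $\re u>2$. By (\ref{resolvent}) and (\ref{lindelof}), the same is true for $\re s>1+\delta^2/8$, $\re u>1-\delta$. The convex hull of these two tubes contains $\re s,\re u>1-\delta'$ for some $\delta'>0$.

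Bochner's theorem \cite[Theorem 2.5.10]{Hor} extends $\widetilde Z$ to the hull. It also preserves the growth: $\widetilde Z/(su)^N$ is bounded for large $N$, and the extension of a function takes no new values. Hence $(Z-Z_{-3})(s,s)$ continues, with a pole of order at most $\alpha+\beta$.

Suppose $\alpha\ge1$. For $\re u>2$, Lemma \ref{difference} shows that $\widetilde Z(1,u)$ agrees with the same expression formed from $Z_*^++Z_*^-$. By analytic continuation in $u$, we get $\widetilde Z(1,1)>0$, so the order is exactly $\alpha+\beta$. Finally, $Z_{-3}$ and $Z-Z_{-3}$ are both positive for real $s=u>1$, so their poles cannot cancel. In all cases the order for $Z(s,s)$ is $\max(2\beta,\alpha+\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heights}]
The definition of $H$ makes sense for every pair $(K,\chi)$ with $\chi^2=1$. Let $\mathcal D(s)$ be the sum of $H(K,\chi)^{-s/a}$ over all these pairs. As before, the sum over $\chi$ is a product of local sums $w'_p(K_p,s)$. Let $z$ be the central involution. For $p\ge5$, the local sum is $1+p^{-s\wt(z)/a}$ if $K_p$ is unramified. It runs over the two classes of reflections if $K_p$ is partially ramified, and over the classes of order $3$ and $6$ if $K_p$ is totally ramified.

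Dividing by $1+p^{-s\wt(z)/a}$ gives weights of type $(\alpha,\beta)$, with $\theta=1+1/a$. The product of the factors removed is $\zeta(s)^\gamma$ times a product that converges absolutely near $\re s=1$. By Lemma \ref{general}, $\mathcal D(s)$ continues to $\re s>1-\delta$ with polynomial growth, and its pole has order $\beta+\gamma+\max(\alpha,\beta)$.

The subseries with $\chi=1$ and with $\chi=\chi_K$ also continue, by Lemma \ref{general} applied to their own weights. Removing them does not lower the order of the pole. Indeed, for each $K$ choose $\chi_0\in\{\chi_{-3},\chi_{-4}\}$ different from $\chi_K$. The pairs $(K,\chi_0)$ and $(K,\chi_0\chi_K)$ give $D_6$ fields, and their heights are within a bounded factor of those of $(K,1)$ and $(K,\chi_K)$. So for real $1<s<2$, the terms removed are bounded by a constant multiple of the terms kept. The Tauberian theorem, with $X^{1/a}$ in place of $X$, completes the proof.
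\end{proof}

For the discriminant of the normal closure, the involutions have weight $6$ and the elements of order $3$ and $6$ have weights $8$ and $10$. Thus $(a,\alpha,\beta,\gamma)=(6,2,0,1)$. Each Galois $D_6$ field is the normal closure of exactly two sextic fields, so this gives the count stated after Theorem \ref{heights}.

\begin{thebibliography}{MTTW}
\bibitem[AB]{AB} B. Alberts and A. Bucur, \emph{Counting number fields using multiple Dirichlet series}, arXiv:2602.23619.
\bibitem[AO]{AO} B. Alberts and E. O'Dorney, \emph{Harmonic analysis and statistics of the first Galois cohomology group}, Res. Math. Sci. \textbf{8} (2021).
\bibitem[ASVW]{ASVW} S. A. Altu\u g, A. Shankar, I. Varma, and K. H. Wilson, \emph{The number of $D_4$-fields ordered by conductor}, J. Eur. Math. Soc. \textbf{23} (2021), 2733--2785.
\bibitem[BBP]{BBP} K. Belabas, M. Bhargava, and C. Pomerance, \emph{Error estimates for the Davenport--Heilbronn theorems}, Duke Math. J. \textbf{153} (2010), 173--210.
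\bibitem[BST]{BST} M. Bhargava, A. Shankar, and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. \textbf{193} (2013), 439--499.
\bibitem[BTT]{BTT} M. Bhargava, T. Taniguchi, and F. Thorne, \emph{Improved error estimates for the Davenport--Heilbronn theorems}, Math. Ann. \textbf{389} (2024), 3471--3512.
\bibitem[CLT]{CLT} A. Chambert-Loir and Y. Tschinkel, \emph{Fonctions z\^eta des hauteurs des espaces fibr\'es}, in Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001.
\bibitem[CT]{CT} H. Cohen and F. Thorne, \emph{Dirichlet series associated to cubic fields with given quadratic resolvent}, Michigan Math. J. \textbf{63} (2014), 253--273.
\bibitem[EMMV]{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi, and A. Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. \textbf{33} (2020), 223--289.
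\bibitem[EMM]{EMM} A. Eskin, G. Margulis, and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.
\bibitem[Fr]{Fr} M. Friedrichsen, \emph{A secondary term for $D_4$ quartic fields ordered by conductor}, arXiv preprint, 2021.
\bibitem[H\"o]{Hor} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem[HT]{HT} P. Humphries and J. Thorner, \emph{Zeros of Rankin--Selberg $L$-functions in families}, Compos. Math. \textbf{160} (2024); arXiv:2103.05634.
\bibitem[KLST]{KLST} P. Koymans, R. J. Lemke Oliver, E. Sofos, and F. Thorne, \emph{Asymptotics for $6$-torsion and $D_6$-extensions}, arXiv:2512.21920.
\bibitem[Lee]{Lee} J. Lee, \emph{Counting algebraic tori over $\Q$ by Artin conductor}, arXiv:2104.02855.
\bibitem[MTTW]{MTTW} R. Masri, F. Thorne, W.-L. Tsai, and J. Wang, \emph{Malle's conjecture for $G\times A$, with $G=S_3,S_4,S_5$}, arXiv preprint, 2020.
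\bibitem[ST]{ST} A. Shankar and F. Thorne, \emph{On the asymptotics of cubic fields ordered by general invariants}, Comment. Math. Helv. \textbf{99} (2024).
\bibitem[TT]{TT} T. Taniguchi and F. Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. \textbf{162} (2013), 2451--2508.
\bibitem[We]{Weil} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. \textbf{23}, Birkh\"auser, 1982.
\end{thebibliography}

\end{document}
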